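\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}

\newcommand{\bm}{\boldsymbol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\res}{{\upharpoonright}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\rk}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\title{Unreachability of Suslin Pointclasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sargsyan conjectured from $AD^+$ that there is no $\kappa^+$-sequence of distinct $\kappa$-Suslin sets when $\kappa$ is a regular Suslin cardinal. Levinson, Neeman, and Sargsyan verified this for the inductive-like pointclasses of $L(\R)$. We prove the conjecture, and compute the optimal bound at every Suslin cardinal. Under $ZF+AD+DC_\R$, the least ordinal which is not the length of a sequence of distinct $\kappa$-Suslin sets is $\kappa^+$ if $\cof(\kappa)>\omega$ and $\kappa^{++}$ if $\cof(\kappa)=\omega$. If $\kappa$ is regular or has cofinality $\omega$, we also show that a pointclass contains a $\kappa^+$-sequence of distinct sets exactly when it contains every effectively $\kappa^+$-Borel set. This proves a conjecture of Levinson. The proofs use no inner model theory.
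\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

\begin{definition}
Let $\bm{\Gamma}$ be a boldface pointclass. An ordinal $\lambda$ is $\bm{\Gamma}$-reachable if $\lambda$ injects into $\bm{\Gamma}$. Otherwise $\lambda$ is $\bm{\Gamma}$-unreachable.
\end{definition}

Under determinacy, the least $\bm{\Gamma}$-unreachable ordinal is a cardinal which grows with the complexity of $\bm{\Gamma}$, and one would like to compute it. There is an $\omega_1$-sequence of distinct Borel sets, and Harrington showed in \cite{Har} that such a sequence must exhaust the Borel hierarchy.

\begin{theorem}[Harrington]
\label{harrington}
Assume $ZF+AD+DC$. No class $\bm{\Pi^0_\beta}$ with $\beta<\omega_1$ contains an $\omega_1$-sequence of distinct sets.
\end{theorem}

Kechris took up the problem for the projective pointclasses in \cite{Kec78}, where he conjectured that $\bm{\delta^1_{2n+2}}$ is $\bm{\Sigma^1_{2n+2}}$-unreachable. Jackson and Martin ruled out monotone sequences of this length, and proved a corresponding result at other Suslin cardinals (see \cite{JM} and \cite{Jac90}). Jackson used the strong partition property of $\bm{\delta^1_{2n+1}}$ to rule out sequences of distinct $\bm{\Delta^1_{2n+2}}$ sets \cite{Jac90}. The conjecture itself was settled with inner model theory, by Hjorth for $n=0$ \cite{Hjo} and by Sargsyan for all $n$ \cite{Sar}.

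\begin{theorem}[Hjorth, Sargsyan]
\label{projective}
Assume $ZF+AD+DC$. For each $n$, there is no $\bm{\delta^1_{2n+2}}$-sequence of distinct $\bm{\Sigma^1_{2n+2}}$ sets.
\end{theorem}

Write $S(\kappa)$ for the class of $\kappa$-Suslin sets. We have $\bm{\Sigma^1_{2n+2}}=S(\bm{\delta^1_{2n+1}})$ and $\bm{\delta^1_{2n+2}}=(\bm{\delta^1_{2n+1}})^+$. So Theorem \ref{projective} is an instance of the following statement from \cite{Sar}.

\begin{conjecture}[Sargsyan]
\label{sargsyan conj}
Assume $AD^+$. Then $\kappa^+$ is $S(\kappa)$-unreachable for every uncountable regular Suslin cardinal $\kappa$.
\end{conjecture}

The closest earlier work is \cite{LNS}, which establishes a further family of instances by analyzing directed systems of suitable mice.

\begin{theorem}[Levinson, Neeman, Sargsyan]
\label{lns}
Assume $ZF+AD+DC+V=L(\R)$. Conjecture \ref{sargsyan conj} holds at each $\kappa$ for which $S(\kappa)$ is inductive-like.
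\end{theorem}

The remaining regular Suslin cardinals of $L(\R)$ are the subject of Conjecture 4.1 of \cite{LNS}. In another direction, Levinson \cite{Lev} adapted the method to some pointclasses between $\bm{\Sigma^1_{2n+2}}$ and $\bm{\Delta^1_{2n+3}}$. He conjectured that Theorem \ref{harrington} lifts to the third level of the projective hierarchy, and noted that the higher odd levels were open as well.

\begin{conjecture}[Levinson]
\label{levinson conj}
Assume $ZF+AD+DC$. Then $\aleph_{\omega+1}$ is $\bm{\Gamma}$-unreachable for every pointclass $\bm{\Gamma}$ properly contained in $\bm{\Delta^1_3}$.
\end{conjecture}

Our first theorem solves the problem for every Suslin pointclass.

\begin{theorem}
\label{main}
Assume $ZF+AD+DC_\R$, and let $\kappa$ be a Suslin cardinal. The least $S(\kappa)$-unreachable ordinal is $\kappa^+$ if $\cof(\kappa)>\omega$, and is $\kappa^{++}$ if $\cof(\kappa)=\omega$.
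\end{theorem}

Since $AD^+$ includes $DC_\R$, this proves Conjecture \ref{sargsyan conj} and Conjecture 4.1 of \cite{LNS}. It also covers the singular Suslin cardinals, which neither conjecture addresses.

Our second theorem locates the exact point in the Wadge hierarchy at which $\kappa^+$ becomes reachable. Let $\B(\kappa)$ be the class of effectively $\kappa^+$-Borel sets, that is, of sets with an $\infty$-Borel code of size $\kappa$.

\begin{theorem}
\label{threshold}
Assume $ZF+AD+DC_\R$. Let $\kappa$ be a Suslin cardinal which is regular or has cofinality $\omega$, and let $\bm{\Gamma}$ be any boldface pointclass. Then $\kappa^+$ is $\bm{\Gamma}$-reachable if and only if $\B(\kappa)\subseteq\bm{\Gamma}$.
\end{theorem}

For $\kappa=\omega$ this is Theorem \ref{harrington}. For uncountable regular $\kappa$, the class $S(\kappa)$ is a proper subclass of $\B(\kappa)$, so Theorem \ref{threshold} is stronger than Conjecture \ref{sargsyan conj}. If $\cof(\kappa)=\omega$, then $\B(\kappa)$ consists of the sets which are both $\kappa$-Suslin and co-$\kappa$-Suslin. Recall that $\bm{\Sigma^1_{2n+1}}=S(\kappa)$ for a Suslin cardinal $\kappa$ of cofinality $\omega$ with $\kappa^+=\bm{\delta^1_{2n+1}}$. We obtain Conjecture \ref{levinson conj} and its analogues at all levels.

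\begin{corollary}
Assume $ZF+AD+DC_\R$, and let $\bm{\Gamma}$ be a boldface pointclass.
\begin{enumerate}
\item $\bm{\delta^1_{2n+1}}$ is $\bm{\Gamma}$-reachable if and only if $\bm{\Delta^1_{2n+1}}\subseteq\bm{\Gamma}$.
\item $\bm{\delta^1_{2n+2}}$ is $\bm{\Gamma}$-reachable if and only if $\B(\bm{\delta^1_{2n+1}})\subseteq\bm{\Gamma}$.
\end{enumerate}
\end{corollary}

Both theorems come from a single game on the integers. In particular, we get proofs of Theorems \ref{projective} and \ref{lns} within classical descriptive set theory.

\section{Background}
\label{background}

We take for granted the material on Suslin sets and the Coding Lemma in \cite{Mos}. Section \ref{suslin section} lists the properties of Suslin pointclasses that we quote from the literature. Section \ref{borel section} introduces Borel codes, and Section \ref{ordinal section} fixes a coding of ordinals below $\kappa^+$ by reals. We work in $ZF+AD+DC$ until Section \ref{dc section}, where $DC$ is weakened to $DC_\R$.

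As usual $\R=\omega^\omega$, and countable products of copies of $\R$ are identified with $\R$. A pointclass is closed under continuous preimages. The rank of a wellfounded relation is the supremum of $\rk(r)+1$ over all points $r$, and the rank of a wellfounded tree is the rank of its root. If $T$ is a tree on $\omega\times\kappa$, then $p[T]$ is its projection, $T_x$ is its section at $x$, and $T\res\xi$ is its restriction to $\omega\times\xi$.

\subsection{The Suslin Pointclasses}
\label{suslin section}

An infinite cardinal $\kappa$ is a Suslin cardinal if some set is $\kappa$-Suslin but not $\lambda$-Suslin for any $\lambda<\kappa$. The class $S(\kappa)$ contains the analytic sets and is closed under projections, countable unions, and countable intersections. Let $\Delta(\kappa)$ be the class of sets $A$ such that both $A$ and its complement are in $S(\kappa)$.

The next fact collects standard results of Kechris, Martin, Steel, and Jackson. See \cite{Kec81}, \cite{JM}, and Sections 2 and 3 of \cite{Jac10}, in particular the classification of the Suslin cardinals given there.

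\begin{fact}
\label{structure}
Let $\kappa$ be a Suslin cardinal.
\begin{enumerate}
\item\label{universal} $S(\kappa)$ is non-selfdual, and hence has a universal set.
\item\label{unions} If $\cof(\kappa)>\omega$, then $S(\kappa)$ is closed under unions of length $\kappa$.
\item\label{cof omega} If $\cof(\kappa)=\omega$, then $\Delta(\kappa)$ is closed under unions of length $\kappa$, and $\kappa^+$ is a Suslin cardinal.
\item\label{below} If $\cof(\kappa)>\omega$, then $\kappa$ is either the successor of a Suslin cardinal of cofinality $\omega$ or a limit of such cardinals.
\end{enumerate}
\end{fact}

We also use the Kunen--Martin Theorem (2G.2 of \cite{Mos}). The second sentence below records that its proof is uniform in a real parameter.

\begin{theorem}[Kunen, Martin]
\label{km}
Every $\kappa$-Suslin wellfounded relation has rank less than $\kappa^+$. Moreover, if $R\subseteq\R\times\R^2$ is $\kappa$-Suslin, there is a tree $K$ on $\omega\times\kappa$ such that whenever the relation $R_w$ is wellfounded, $K_w$ is wellfounded and $\rk(R_w)\leq\rk(K_w)$.
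\end{theorem}

\begin{lemma}
\label{complements}
If $\kappa$ is a Suslin cardinal and $\lambda<\kappa$, then $S(\lambda)\subseteq\Delta(\kappa)$.
\end{lemma}
\begin{proof}
Fix $A\in S(\kappa)\setminus S(\lambda)$, and let $B\in S(\lambda)$. Then $A$ is not a continuous preimage of $B$. By Wadge's Lemma, the complement of $B$ is a continuous preimage of $A$.
\end{proof}

\subsection{Borel Codes}
\label{borel section}

\begin{definition}
A code of size $\kappa$ consists of a wellfounded relation $\prec$ on $\kappa$ and a sequence $\langle O_i:i<\kappa\rangle$ of open sets. It determines sets $B_i$ by the recursion
\[
B_i=O_i\cup\bigcup_{j\prec i}(\R\setminus B_j),
\]
and we say it codes $B_0$. $\B(\kappa)$ is the class of sets with a code of size $\kappa$.
\end{definition}

$\B(\kappa)$ is a pointclass closed under complements. It is closed under unions and intersections of length $\kappa$, provided a sequence of codes for the sets is given.

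\begin{lemma}
\label{borel basics}
Let $\kappa$ be a Suslin cardinal.
\begin{enumerate}
\item\label{rank sets} If $T$ is a tree on $\omega\times\kappa$ and $\beta<\kappa^+$, then the set of $x$ such that $T_x$ is wellfounded of rank $\beta$ is in $\B(\kappa)$.
\item\label{borel in delta} If $\cof(\kappa)=\omega$, then $\B(\kappa)\subseteq\Delta(\kappa)$.
\item\label{small borel} If $\cof(\kappa)>\omega$, then $\B(\lambda)\subseteq S(\kappa)\subseteq\B(\kappa)$ for every infinite cardinal $\lambda<\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $s\in\kappa^{<\omega}$, let $H(s,\beta)$ be the set of $x$ such that either $s\notin T_x$, or $T_x$ is wellfounded below $s$ and $s$ has rank less than $\beta$. Then
\[
H(s,\beta)=\{x:s\notin T_x\}\cup\bigcup_{\beta'<\beta}\ \bigcap_{\nu<\kappa}H(s^\frown\langle\nu\rangle,\beta').
\]
For $\beta<\kappa^+$ this recursion yields a code of size $\kappa$, which gives (\ref{rank sets}). Part (\ref{borel in delta}) follows from Fact \ref{structure}(\ref{cof omega}) by induction along a code.

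For (\ref{small borel}), Fact \ref{structure}(\ref{below}) gives a Suslin cardinal $\lambda'$ of cofinality $\omega$ with $\lambda\leq\lambda'<\kappa$. So $\B(\lambda)\subseteq\B(\lambda')\subseteq S(\lambda')\subseteq S(\kappa)$. Finally, $p[T]=\bigcup_{\xi<\kappa}p[T\res\xi]$. A wellfounded tree on $\xi<\kappa$ has rank less than $\kappa$. So the recursion above, applied to $T\res\xi$ with $\beta=\kappa$, gives a code for $p[T\res\xi]$ uniformly in $\xi$.
\end{proof}

\subsection{Codes for Ordinals}
\label{ordinal section}

The three lemmas of this section are standard. They include the lower bounds in our theorems, so we give the proofs.

\begin{lemma}
\label{disjoint}
Let $\kappa$ be a Suslin cardinal. If $\cof(\kappa)>\omega$, there is a $\kappa$-sequence of pairwise disjoint, nonempty sets in $S(\kappa)$. If $\cof(\kappa)=\omega$, there is a $\kappa^+$-sequence of pairwise disjoint, nonempty sets in $\Delta(\kappa)$.
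\end{lemma}
\begin{proof}
Suppose $\cof(\kappa)>\omega$. Fix a tree $T$ on $\omega\times\kappa$ such that $p[T]$ is not $\lambda$-Suslin for any $\lambda<\kappa$. For $x\in p[T]$, let $\xi(x)<\kappa$ be least such that $x\in p[T\res\xi(x)]$, and let $\ell(x)$ be the leftmost branch of $(T\res\xi(x))_x$. For $\xi<\kappa$ and $t\in\xi^{<\omega}$, let
\[
P_{\xi,t}=\{x\in p[T]:\xi(x)=\xi\text{ and }t\subset\ell(x)\}.
\]
This is the difference of two sets which are Suslin via trees of size less than $\kappa$. So $P_{\xi,t}\in S(\kappa)$ by Lemma \ref{complements}.

Let $N$ be the set of $(\xi,t)$ with $P_{\xi,t}\neq\emptyset$. Restricting $T$ to the ordinals which occur in members of $N$ does not change its projection, so $|N|=\kappa$. As $\cof(\kappa)>\omega$, there is $n$ such that $\kappa$ many $(\xi,t)\in N$ have $t$ of length $n$. The corresponding sets $P_{\xi,t}$ are pairwise disjoint.

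Now suppose $\cof(\kappa)=\omega$, and fix $T$ with $p[T]\in S(\kappa)\setminus\Delta(\kappa)$. The complement of $p[T]$ is the disjoint union of the sets $\{x:\rk(T_x)=\beta\}$ for $\beta<\kappa^+$. These are in $\Delta(\kappa)$ by Lemma \ref{borel basics}. By Fact \ref{structure}(\ref{cof omega}), more than $\kappa$ of them are nonempty.
\end{proof}

Fix a Suslin cardinal $\kappa$ and a set $R\subseteq\R\times\R^2$ which is universal for the $\kappa$-Suslin binary relations. We read $(r',r)\in R_w$ as saying that $r'$ is below $r$. Let $\WF$ be the set of $w$ such that $R_w$ is wellfounded, and for $w\in\WF$ let $|w|=\rk(R_w)$.

\begin{lemma}
\label{ordinal codes}
\begin{enumerate}
\item\label{bounded} If $Y\subseteq\WF$ is $\kappa$-Suslin, then $\sup_{w\in Y}|w|<\kappa^+$.
\item\label{unbounded} $\{|w|:w\in\WF\}$ is unbounded in $\kappa^+$.
\item\label{regular} $\kappa^+$ is regular.
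\end{enumerate}
\end{lemma}
\begin{proof}
For (\ref{bounded}), apply Theorem \ref{km} to the disjoint sum of the relations $R_w$ for $w\in Y$. For (\ref{unbounded}), let $\langle P_\xi:\xi<\kappa\rangle$ come from Lemma \ref{disjoint}. If $W$ is a wellordering of $\kappa$, then $\bigcup_{\xi W\eta}P_\xi\times P_\eta$ is $\kappa$-Suslin by Fact \ref{structure}. Its rank is the order type of $W$.

For (\ref{regular}), suppose $h:\kappa\to\kappa^+$ is cofinal. Apply the Coding Lemma to $S(\kappa)$ and the relation $\bigcup_{\xi<\eta<\kappa}P_\xi\times P_\eta$. We get a $\kappa$-Suslin set $Y\subseteq\WF$ which, for each $\xi<\kappa$, contains some $w$ with $|w|\geq h(\xi)$. This contradicts (\ref{bounded}).
\end{proof}

\begin{lemma}
\label{borel reaches}
$\kappa^+$ is $\B(\kappa)$-reachable.
\end{lemma}
\begin{proof}
Let $K$ be the tree given by Theorem \ref{km} for $R$. The sets $\{w:\rk(K_w)=\beta\}$ for $\beta<\kappa^+$ are pairwise disjoint and in $\B(\kappa)$. By Lemma \ref{ordinal codes}, $\kappa^+$ of them are nonempty.
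\end{proof}

For $u=\langle u_n:n<\omega\rangle\in\WF^\omega$, let $|u|=\sup_n|u_n|$. This is again below $\kappa^+$.

\section{The Proof}
\label{proof section}

We keep $\kappa$, $R$, and $\WF$ as in Section \ref{ordinal section}. We also fix a set $U\subseteq\R^2$, and write $\chi$ for its characteristic function. Our goal is to show, under suitable hypotheses on $U$, that there is no $\kappa^+$-sequence of distinct sections $U_z=\{a:(z,a)\in U\}$.

The idea is as follows. Let $\langle A_\alpha:\alpha<\kappa^+\rangle$ be a sequence of sections. Player I names a real $a$ and two ordinals $\alpha$ and $\beta$, while Player II names a real $z$. Only one of the two ordinals counts: $\alpha$ if $a\notin U_z$, and $\beta$ if $a\in U_z$. Player II must make $U_z$ equal to the set indexed by the ordinal which counts. If she can always do this, then $A_\alpha\subseteq A_\beta$. To give her a winning strategy, we allow her to replace the ordinal which counts by a larger one. The main work is to show that a strategy can make only bounded use of this freedom, even though the complement of $U$ need not be $\kappa$-Suslin.

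Section \ref{failure section} isolates the boundedness property we need, and Section \ref{game section} analyzes the game. Sections \ref{approx section} and \ref{bounded section} establish the boundedness property when $\cof(\kappa)>\omega$. The two main theorems are deduced in Section \ref{main section}.

Penalizing the first player to present a bad code, and then applying boundedness, is the method of Solovay's and Martin's games for measurability and partition properties (see Section 2 of \cite{Jac10}). Choosing between two objects according to the truth of a statement is familiar from the Rice--Shapiro theorem and from the pairs of structures of \cite{AK}. The approximations in Section \ref{approx section} are transfinite relatives of the true stages of \cite{Mon}.

\subsection{Failure Functions}
\label{failure section}

Let $\X=\R^\omega\times\R^\omega$. We write $x\in\X$ as $(x^0,x^1)$, where $x^i=\langle x^i_n:n<\omega\rangle$. Say $x$ is \emph{total} if $x^0,x^1\in\WF^\omega$. Given $q\in\R^2$, the half of $x$ which counts is $x^{\chi(q)}$. The symbol $\infty$ is regarded as larger than every ordinal.

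\begin{definition}
\label{failure def}
A failure function for $U$ is a function $f:\R^2\times\X\to\kappa\cup\{\infty\}$ with the following properties.
\begin{enumerate}[label=\textup{(F\arabic*)},ref=F\arabic*]
\item\label{F1} If $x$ is total, then $f(q,x)=\infty$.
\item\label{F2} If $f(q,x)=\infty$, then $x^{\chi(q)}\in\WF^\omega$.
\item\label{F3} Suppose $Z\subseteq\R^2\times\X\times\X$ is analytic and $f(q,x)\leq f(q,y)$ for all $(q,x,y)\in Z$. Then for all $m<\omega$ and $s\in\WF^{m+1}$, the set
\[
\{|y^{\chi(q)}_m|:(q,x,y)\in Z,\ x\text{ is total, and }s\subset x^{\chi(q)}\}
\]
is bounded below $\kappa^+$.
\end{enumerate}
\end{definition}

The ordinals in (\ref{F3}) are defined. Indeed, if $(q,x,y)\in Z$ and $x$ is total, then $f(q,y)=\infty$ by (\ref{F1}), so $y^{\chi(q)}\in\WF^\omega$ by (\ref{F2}). One should think of $f(q,x)$ as the time at which $x$ is first caught presenting a bad code.

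\begin{lemma}
\label{delta failure}
If $U\in\Delta(\kappa)$, then $U$ has a failure function.
\end{lemma}
\begin{proof}
Let $f(q,x)$ be the least $n$ such that $x^{\chi(q)}_n\notin\WF$, and $\infty$ if there is none. Properties (\ref{F1}) and (\ref{F2}) are clear. Given $Z$, $m$, and $s$ as in (\ref{F3}), let
\[
Y=\{y^{\chi(q)}_m:(q,x,y)\in Z\text{ and }s\subset x^{\chi(q)}\}.
\]
$Y$ is $\kappa$-Suslin because $U$ and its complement are. For each triple contributing to $Y$ we have $m<f(q,x)\leq f(q,y)$, so $Y\subseteq\WF$. Now apply Lemma \ref{ordinal codes}(\ref{bounded}).
\end{proof}

Suppose $f$ is a failure function for $U$ and $Z$ is as in (\ref{F3}). Say $u\in\WF^\omega$ is \emph{$Z$-closed} if $|y^{\chi(q)}|\leq|u|$ whenever $(q,x,y)\in Z$, $x$ is total, and $x^{\chi(q)}=u$.

\begin{lemma}
\label{closed}
$\{|u|:u\text{ is }Z\text{-closed}\}$ is stationary in $\kappa^+$.
\end{lemma}
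\begin{proof}
For $s\in\WF^{m+1}$, let $b(s)<\kappa^+$ be the supremum of the set in (\ref{F3}). Let $C\subseteq\kappa^+$ be club. By $DC$ and Lemma \ref{ordinal codes}(\ref{unbounded}), there is $u\in\WF^\omega$ such that for every $m$, $|u_{m+1}|$ is greater than both $b(\langle u_0,\dots,u_m\rangle)$ and the least element of $C$ above $|u_m|$. Then $|u|\in C$. If $(q,x,y)\in Z$, $x$ is total, and $x^{\chi(q)}=u$, then $|y^{\chi(q)}_m|<|u_{m+1}|$ for every $m$. So $u$ is $Z$-closed.
\end{proof}

\subsection{The Game}
\label{game section}

\begin{theorem}
\label{game}
Suppose $U$ has a failure function. Then every sequence $\langle A_\alpha:\alpha<\kappa^+\rangle$ of sections of $U$ is constant on a stationary subset of $\kappa^+$.
\end{theorem}
\begin{proof}
Let $f$ be a failure function for $U$. Consider the following game on $\omega$. Player I produces a real coding a pair $(a,x)\in\R\times\X$, and Player II produces a real coding a pair $(z,y)\in\R\times\R^\omega$. Put $q=(z,a)$ and $\hat y=(y,y)\in\X$. The winner is decided by two rules.
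\begin{enumerate}[(i)]
\item If $f(q,x)$ and $f(q,\hat y)$ are not both $\infty$, then II wins if and only if $f(q,x)\leq f(q,\hat y)$.
\item If both are $\infty$, let $\alpha=\max(|x^{\chi(q)}|,|y|)$, which is defined by (\ref{F2}). Then II wins if and only if $U_z=A_\alpha$.
\end{enumerate}
Observe that $f(q,x)\leq f(q,\hat y)$ in every run won by II, and $f(q,\hat y)\leq f(q,x)$ in every run won by I.

\begin{claim}
Player I has no winning strategy.
\end{claim}
\begin{proof}
Suppose $\sigma$ is one. Let $Z$ be the set of triples $(q,\hat y,x)$ arising from runs according to $\sigma$. Then $Z$ is a continuous image of $\R$, and it satisfies the hypothesis of (\ref{F3}) by the observation above. Take a $Z$-closed $u$, and take $z$ such that $U_z=A_{|u|}$.

Let II play $(z,u)$ against $\sigma$, and let $(a,x)$ be the play of I. Since $\hat u$ is total, $f(q,\hat u)=\infty$, and hence $f(q,x)=\infty$. So rule (ii) applies. Since $u$ is $Z$-closed, $|x^{\chi(q)}|\leq|u|$. Thus $\alpha=|u|$ and II wins this run, a contradiction.
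\end{proof}

By $AD$, Player II has a winning strategy $\tau$. Now let $Z$ be the set of triples $(q,x,\hat y)$ arising from runs according to $\tau$. Again $Z$ satisfies the hypothesis of (\ref{F3}).

\begin{claim}
\label{switch}
If $u$ and $v$ are $Z$-closed, then $A_{|u|}\subseteq A_{|v|}$.
\end{claim}
\begin{proof}
Let $a\in A_{|u|}$. Have I play $a$ together with $x=(u,v)$, and let $(z,y)$ be the response of $\tau$. Since $x$ is total, $f(q,x)=\infty$, and hence $f(q,\hat y)=\infty$. So rule (ii) applies. Whichever value $\chi(q)$ takes, $x^{\chi(q)}$ is $Z$-closed, so $|y|\leq|x^{\chi(q)}|$. As II wins the run,
\[
U_z=\begin{cases}A_{|u|}&\text{if }a\notin U_z,\\ A_{|v|}&\text{if }a\in U_z.\end{cases}
\]
The first case is impossible, because $a\in A_{|u|}$. So $a\in U_z=A_{|v|}$.
\end{proof}

Applying Claim \ref{switch} in both directions, $A_{|u|}$ is the same set for all $Z$-closed $u$. The theorem follows from Lemma \ref{closed}.
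\end{proof}

\subsection{Approximations}
\label{approx section}

In this section and the next, we assume $\rho=\cof(\kappa)$ is uncountable. Fix a strictly increasing sequence $\langle\kappa_\xi:\xi<\rho\rangle$ of infinite ordinals which is cofinal in $\kappa$.

An approximation to $U$ makes a guess at $\chi(q)$ at each stage $\xi<\rho$. It also provides a $\kappa$-Suslin way to certify, along an $\omega$-sequence of stages, what the guess at their limit will be.

\begin{definition}
\label{approx def}
An approximation to $U$ consists of functions $g_\xi:\R^2\to\{0,1\}$ for $\xi<\rho$ and relations $\lhd_q\subseteq\{(\xi,\eta):\xi<\eta<\rho\}$ for $q\in\R^2$, with the following properties.
\begin{enumerate}[label=\textup{(A\arabic*)},ref=A\arabic*]
\item\label{A1} For all $\xi<\eta<\rho$ and $i\in\{0,1\}$, the set $\{q:\xi\lhd_q\eta\text{ and }g_\xi(q)=i\}$ is $\kappa$-Suslin.
\item\label{A2} If $\xi_0\lhd_q\xi_1\lhd_q\cdots$ and $\xi=\sup_k\xi_k$, then $g_\xi(q)=g_{\xi_0}(q)$.
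\item\label{A3} For each $q$ there is an unbounded set $C_q\subseteq\rho$ such that $g_\xi(q)=\chi(q)$ for all $\xi\in C_q$, and $\xi\lhd_q\eta$ for all $\xi<\eta$ in $C_q$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{suslin approx}
If $U$ is $\kappa$-Suslin, then $U$ has an approximation.
\end{lemma}
\begin{proof}
Let $U=p[T]$, where $T$ is a tree on $\omega\times\kappa$. Let $g_\xi$ be the characteristic function of $U^\xi=\bigcup_{\zeta<\xi}p[T\res\kappa_\zeta]$. Put $\xi\lhd_q\eta$ if $\xi<\eta$ and $g_\xi(q)=g_\eta(q)$.

Each $U^\xi$ is $|\kappa_\xi|$-Suslin, so (\ref{A1}) follows from Lemma \ref{complements}. The sequence $\langle U^\xi:\xi<\rho\rangle$ is increasing and continuous, which gives (\ref{A2}). Its union is $U$ because $\rho>\omega$, so (\ref{A3}) holds with $C_q$ a final segment of $\rho$.
\end{proof}

\begin{lemma}
\label{borel approx}
If $\kappa$ is regular and $U\in\B(\kappa)$, then $U$ has an approximation.
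\end{lemma}
\begin{proof}
Here $\rho=\kappa$. Fix a code $(\prec,\langle O_i:i<\kappa\rangle)$ for $U$, with associated sets $B_i\subseteq\R^2$. For $\xi<\kappa$ and $i<1+\xi$, define by recursion on $\prec$
\begin{equation}
\label{local recursion}
B^\xi_i=O_i\cup\bigcup\{\R^2\setminus B^\xi_j:j\prec i\text{ and }j<1+\xi\}.
\end{equation}
Let $g_\xi$ be the characteristic function of $B^\xi_0$. Put $\xi\lhd_q\eta$ if $\xi<\eta$ and
\[
(\forall i<1+\xi)\,(q\in B^\xi_i\iff q\in B^\eta_i).
\]

The set in (\ref{A1}) has a code of size $\max(|\eta|,\omega)<\kappa$. So it is $\kappa$-Suslin by Lemma \ref{borel basics}(\ref{small borel}).

For (\ref{A2}), suppose $\xi_0\lhd_q\xi_1\lhd_q\cdots$ has supremum $\xi$. For $i<1+\xi$, the truth value of $q\in B^{\xi_k}_i$ is the same for all $k$ with $i<1+\xi_k$. Call it $e(i)$. If $e(i)$ is true and $q\notin O_i$, then (\ref{local recursion}) at any such stage $\xi_k$ provides $j\prec i$ with $j<1+\xi$ and $e(j)$ false. Conversely, suppose $q\in O_i$, or suppose $j\prec i$, $j<1+\xi$, and $e(j)$ is false. Then (\ref{local recursion}) at a sufficiently large stage $\xi_k$ shows $e(i)$ is true. So $e$ obeys the recursion for stage $\xi$. Since $\prec$ is wellfounded, $e(i)$ is the truth value of $q\in B^\xi_i$. Taking $i=0$ gives (\ref{A2}).

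For (\ref{A3}), let $h(i)$ be the least $j\prec i$ such that $q\notin B_j$, or $0$ if there is none. Let $C_q$ be the set of infinite $\xi<\kappa$ which are closed under $h$. It is unbounded because $\kappa$ is regular and uncountable. For $\xi\in C_q$, induction on $\prec$ shows that $q\in B^\xi_i\iff q\in B_i$ for all $i<\xi$. This gives both requirements of (\ref{A3}).
\end{proof}

\subsection{A Boundedness Lemma}
\label{bounded section}

Write $R=p[T]$ for a tree $T$ on $\omega\times\kappa$. For $\xi<\rho$, let $R^\xi=p[T\res\kappa_\xi]$, and let $\WF^\xi$ be the set of $w$ such that $R^\xi_w$ is wellfounded. The sets $R^\xi$ increase with $\xi$, and the sets $\WF^\xi$ decrease. Since $\rho>\omega$, we have
\[
R=\bigcup_{\xi<\rho}R^\xi\qquad\text{and}\qquad\WF=\bigcap_{\xi<\rho}\WF^\xi.
\]
The complement of $\WF^\xi$ is $|\kappa_\xi|$-Suslin. So $\WF^\xi$ is $\kappa$-Suslin, by Lemma \ref{complements}.

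\begin{lemma}
\label{boundedness}
If $U$ has an approximation, then $U$ has a failure function.
\end{lemma}
\begin{proof}
Fix an approximation to $U$. Let $f(q,x)$ be the least ordinal of the form $\omega\cdot\xi+n$ such that $\xi<\rho$, $n<\omega$, and
\[
x^{g_\xi(q)}_n\notin\WF^\xi.
\]
If there is no such ordinal, let $f(q,x)=\infty$. So at stage $\xi$ we inspect only the half of $x$ which is guessed to count.

Property (\ref{F1}) is clear. If $f(q,x)=\infty$, then $x^{\chi(q)}_n\in\WF^\xi$ for all $n$ and all $\xi\in C_q$. As $C_q$ is unbounded, (\ref{F2}) follows.

Let $Z$, $m$, and $s$ be as in (\ref{F3}). It is enough to fix $i\in\{0,1\}$ and find a bound for the triples with $\chi(q)=i$. Define a relation $\sqsubset$ on $Z\times\R\times\rho$ by setting $(t',r',\eta)\sqsubset(t,r,\xi)$ if $t'=t$ and, writing $t=(q,x,y)$,
\begin{enumerate}[(a)]
\item $s\subset x^i$,
\item $\xi\lhd_q\eta$ and $g_\xi(q)=i$,
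\item $x^j_n\in\WF^\eta$ for all $j\in\{0,1\}$ and $n<\omega$, and
\item $(r',r)\in R^\eta_w$, where $w=y^i_m$.
\end{enumerate}
Note that this definition mentions neither $\chi(q)$ nor the totality of $x$.

\begin{claim}
$\sqsubset$ is wellfounded.
\end{claim}
\begin{proof}
Suppose $\langle(t,r_k,\xi_k):k<\omega\rangle$ is descending, where $t=(q,x,y)$. Let $\xi=\sup_k\xi_k$. Then $\xi<\rho$, and $g_\xi(q)=i$ by (b) and (\ref{A2}). By (d), the reals $r_k$ witness that $y^i_m\notin\WF^\xi$. Hence
\[
f(q,y)\leq\omega\cdot\xi+m.
\]
On the other hand, (c) implies that every $x^j_n$ belongs to $\WF^\zeta$ for every $\zeta<\xi$. So $f(q,x)\geq\omega\cdot\xi$. At stage $\xi$ the half inspected is $x^i$, and by (a) we have $x^i_n=s_n\in\WF\subseteq\WF^\xi$ for all $n\leq m$. Hence
\[
f(q,x)>\omega\cdot\xi+m.
\]
This contradicts $(q,x,y)\in Z$.
\end{proof}

\begin{claim}
\label{small rank}
$\rk(\sqsubset)<\kappa^+$.
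\end{claim}
\begin{proof}
For fixed $\xi<\eta<\rho$, each of (a)--(d) is a $\kappa$-Suslin condition on $(t,r',r)$. For (b) this is (\ref{A1}), and (c) is a countable intersection of $\kappa$-Suslin conditions. Also $Z$ is $\kappa$-Suslin, being analytic.

By Lemma \ref{disjoint}, fix pairwise disjoint, nonempty, $\kappa$-Suslin sets $P_\xi$ for $\xi<\rho$. Put $(t',r',e')\sqsubset^*(t,r,e)$ if there are $\xi<\eta<\rho$ such that $e\in P_\xi$, $e'\in P_\eta$, and $(t',r',\eta)\sqsubset(t,r,\xi)$. Then $\sqsubset^*$ is a union of $\rho$ many $\kappa$-Suslin sets, so it is $\kappa$-Suslin by Fact \ref{structure}(\ref{unions}). It is wellfounded, and for $e\in P_\xi$ the rank of $(t,r,e)$ in $\sqsubset^*$ equals the rank of $(t,r,\xi)$ in $\sqsubset$. The claim follows from Theorem \ref{km}.
\end{proof}

\begin{claim}
\label{large rank}
Suppose $t=(q,x,y)\in Z$, $\chi(q)=i$, $x$ is total, and $s\subset x^i$. Then $|y^i_m|\leq\rk(\sqsubset)$.
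\end{claim}
\begin{proof}
Let $w=y^i_m$. We have $w\in\WF$ by (\ref{F1}) and (\ref{F2}). Suppose $\xi\in C_q$ and $(r',r)\in R_w$. Choose $\eta\in C_q$ above $\xi$ and large enough that $(r',r)\in R^\eta_w$. Then $(t,r',\eta)\sqsubset(t,r,\xi)$, since (b) holds by (\ref{A3}) and (c) holds because $x$ is total. It follows by induction on $R_w$ that
\[
\rk_{R_w}(r)\leq\rk_{\sqsubset}(t,r,\xi)
\]
for all $r\in\R$ and $\xi\in C_q$.
\end{proof}

Claims \ref{small rank} and \ref{large rank} give (\ref{F3}).
\end{proof}

\subsection{Main Theorems}
\label{main section}

We now prove both theorems from $ZF+AD+DC$.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $\cof(\kappa)>\omega$. Let $U$ be universal for $S(\kappa)$. By Lemmas \ref{suslin approx} and \ref{boundedness}, $U$ has a failure function. So $\kappa^+$ is $S(\kappa)$-unreachable by Theorem \ref{game}. By Lemma \ref{disjoint}, $\kappa$ is $S(\kappa)$-reachable, and hence so is every ordinal below $\kappa^+$.

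Suppose $\cof(\kappa)=\omega$. By Lemma \ref{disjoint}, $\kappa^+$ is $S(\kappa)$-reachable, and hence so is every ordinal below $\kappa^{++}$. By Fact \ref{structure}(\ref{cof omega}) and Lemma \ref{ordinal codes}(\ref{regular}), $\kappa^+$ is a regular Suslin cardinal. The first case shows that $\kappa^{++}$ is $S(\kappa^+)$-unreachable, and $S(\kappa)\subseteq S(\kappa^+)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}]
If $\B(\kappa)\subseteq\bm{\Gamma}$, then $\kappa^+$ is $\bm{\Gamma}$-reachable by Lemma \ref{borel reaches}.

For the converse, let $\bm{\Lambda}=\Delta(\kappa)$ if $\cof(\kappa)=\omega$, and let $\bm{\Lambda}=\B(\kappa)$ if $\kappa$ is regular and uncountable. In both cases $\bm{\Lambda}$ is a selfdual pointclass containing $\B(\kappa)$. Every subset of $\R^2$ in $\bm{\Lambda}$ has a failure function, by Lemma \ref{delta failure} in the first case and by Lemmas \ref{borel approx} and \ref{boundedness} in the second. We show that if $\bm{\Lambda}\not\subseteq\bm{\Gamma}$, then $\kappa^+$ is $\bm{\Gamma}$-unreachable.

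Fix $B\in\bm{\Lambda}\setminus\bm{\Gamma}$. View each real $z$ as a strategy for Player II in games on $\omega$, and let $h_z:\R\to\R$ be the Lipschitz function it induces. The map $(z,a)\mapsto h_z(a)$ is continuous, so
\[
U=\{(z,a):h_z(a)\notin B\}
\]
is in $\bm{\Lambda}$. If $A\in\bm{\Gamma}$, then $B$ is not a continuous preimage of $A$. By Wadge's Lemma, $A$ is a Lipschitz preimage of the complement of $B$. That is, $A$ is a section of $U$. By Theorem \ref{game}, $\kappa^+$ is $\bm{\Gamma}$-unreachable.
\end{proof}

Taking $\bm{\Gamma}=\B(\kappa)$ in this argument recovers the classical equality $\B(\kappa)=\Delta(\kappa)$ for $\cof(\kappa)=\omega$, which was used in the introduction.

\section{Remarks on Choice and on Singular Cardinals}

Section \ref{dc section} reduces our choice assumption to the one in the statements of the theorems. Section \ref{open section} describes what is left open.

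\subsection{Dependent Choice}
\label{dc section}

Assume only $ZF+AD+DC_\R$, and let $\kappa$ be a Suslin cardinal. Then $\kappa^{++}<\Theta$. Suppose we are given a set $B\subseteq\R$ and a sequence $\vec A$ of sets of reals of length at most $\kappa^{++}$. Choose $E\subseteq\R$ coding $B$, a prewellordering of length $\kappa^{++}$, and the sequence $\vec A$ along this prewellordering.

The model $L(E,\R)$ satisfies $ZF+AD+DC$, and by the Coding Lemma it contains every subset of $\kappa^{++}$. So it computes correctly the cardinals and cofinalities up to $\kappa^{++}$, as well as $S(\lambda)$ and $\B(\lambda)$ for $\lambda\leq\kappa^+$. The sequences witnessing our lower bounds therefore exist in $V$.

A counterexample to an upper bound in Theorem \ref{main} is a sequence $\vec A$, and it would remain a counterexample in $L(E,\R)$. A counterexample to the remaining direction of Theorem \ref{threshold} gives a $\kappa^+$-sequence $\vec A$ of distinct sets, together with a set $B\in\B(\kappa)$ which is not a continuous preimage of any of them. The pointclass generated by $\vec A$ would then be a counterexample in $L(E,\R)$. This completes the proofs of Theorems \ref{main} and \ref{threshold} as stated.

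\subsection{Open Problems}
\label{open section}

Theorem \ref{main} covers all Suslin cardinals, but Theorem \ref{threshold} omits the singular ones of uncountable cofinality. For such $\kappa$, Lemma \ref{borel reaches} still shows that $\kappa^+$ is $\B(\kappa)$-reachable, and Theorem \ref{game} still applies to every set with an approximation. What we lack is Lemma \ref{borel approx}, whose proof uses regularity to find closure points of a function on $\kappa$.

\begin{question}
Does Theorem \ref{threshold} hold for singular Suslin cardinals of uncountable cofinality?
\end{question}

The analogue of Theorem \ref{threshold} also makes sense at cardinals which are not Suslin. The first case is $\kappa=\omega_2$, where \cite{Lev} gives a natural pointclass whose least unreachable ordinal is $\omega_3$. Our argument relies on the Kunen--Martin Theorem and on the closure properties of $S(\kappa)$, and does not recover that result.

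\begin{question}
For which $\kappa<\Theta$ is it true that $\kappa^+$ is $\bm{\Gamma}$-reachable exactly when $\B(\kappa)\subseteq\bm{\Gamma}$?
\end{question}

\end{document}
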